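\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Law}{\mathsf P}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\MV}{\operatorname{MV}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\conv}{\operatorname{conv}}

\title{Hodge index and approximate counting: Kostka numbers and mixed volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give fully polynomial randomized approximation schemes for two families of
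coefficients of volume polynomials. The first consists of the coefficients of
Stanley symmetric functions, and includes all skew Kostka numbers with unary
input. The second consists of the mixed volumes of $n$ lattice polytopes in
$\RR^n$, given by their vertices. We also prove that the flip chain on the
reduced pipe dreams of any permutation mixes in polynomial time.

The proofs apply the Hodge index theorem to the total space of a degeneration.
This gives a Poincar\'e inequality on the dual graph of the special fibre. It
also bounds the cost of turning a random object counted by one coefficient into
a random object counted by an adjacent coefficient.
\end{abstract}

\maketitle

\section{Introduction}

Kostka numbers, coefficients of Schubert polynomials, and mixed volumes of
lattice polytopes are all intersection numbers of nef divisors on irreducible
varieties. Huh, Matherne, M\'esz\'aros, and St.~Dizier realized normalized Schur
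polynomials as volume polynomials \cite{HMMS}. Nguyen-Dang and Wang did so for
Schubert, key, and Grothendieck polynomials \cite{NDW}. In such a model the
Hodge index theorem compares neighbouring coefficients, and the theory of
Lorentzian polynomials \cite{BH} organizes the resulting inequalities. These
inequalities leave the size of a coefficient undetermined. Can a prescribed
coefficient be computed to within one percent in polynomial time?

Exact evaluation is $\#\mathrm P$-hard for mixed volumes \cite{DGH}, and for
Kostka numbers with binary input \cite{Nar}. Log-concavity gives efficient
estimates through capacity bounds, but in general these lose exponential
factors. We remove this loss by applying the Hodge index theorem to more
divisors. After a degeneration, the objects being counted index components of
the special fibre. Every function on the objects then defines a divisor, whose
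self-intersection involves the Dirichlet form of a random walk.

\subsection{The approximation theorems}

A \emph{fully polynomial randomized approximation scheme} (FPRAS) for a quantity
$Z\ge0$ takes an instance and $\varepsilon\in(0,1)$. It runs in time polynomial
in the size of the instance and $1/\varepsilon$, and with probability at least
$3/4$ it returns a number in $[(1-\varepsilon)Z,(1+\varepsilon)Z]$.

Let $F_v$ be the Stanley symmetric function of $v\in S_k$. The coefficient
$[x^\mu]F_v$ counts the reduced factorizations of $v$ into decreasing words of
lengths $\mu_1,\mu_2,\ldots$.

\begin{theorem}\label{thm:kostka}
There is an FPRAS for $[x^\mu]F_v$, with running time polynomial in $k$, the
number of parts of $\mu$, and $1/\varepsilon$. In particular, every skew Kostka
number $K_{\lambda/\kappa,\mu}$ can be approximated in time polynomial in
$|\lambda|$ and $1/\varepsilon$, and there is an FPRAS for the number of reduced
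words of a permutation.
\end{theorem}

The number of rows is arbitrary, and $\mu$ may lie anywhere in the weight
polytope. The same algorithm applies to toric varieties. Normalize mixed volumes
by $\MV(K,\ldots,K)=n!\operatorname{vol}(K)$.

\begin{theorem}\label{thm:mixed}
There is an FPRAS for $\MV(\conv Q_1,\ldots,\conv Q_n)$, where the input consists
of $n$ and finite sets $Q_1,\ldots,Q_n\subset\ZZ^n$ with coordinates in binary.
\end{theorem}

By Bernstein's theorem, this approximates the number of roots in $(\CC^*)^n$ of
a generic sparse polynomial system. The problem of approximating mixed volumes
goes back to Dyer, Gritzmann, and Hufnagel \cite{DGH}. For general convex
bodies, Barvinok obtained the factor $n^{O(n)}$ and Gurvits the factor $e^n$
\cite{Bar,Gur}. Estimates from log-concave polynomials are developed in
\cite{BLP} for contingency tables and in \cite{LZ} for Kostka numbers. To our
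knowledge, neither family above was known to have an FPRAS. We do not treat
Kostka numbers with binary input, Littlewood--Richardson coefficients,
individual coefficients of general Schubert polynomials, or convex bodies given
by oracles.

\subsection{The geometric inequality}

The simplest form of the argument concerns one projective space. A
\emph{ridge} of a pure simplicial complex is a face of codimension one. Write
$F\sim F'$ when two facets share a ridge.

\begin{theorem}\label{thm:poincare}
Let $X$ be an irreducible complex projective variety of dimension $d$. Suppose
that its initial ideal, for integer weights in $[0,W]$, is the Stanley--Reisner
ideal of a complex in which every ridge lies in at most two facets. Then every
real function $f$ on the facets, with mean $\bar f$, satisfies
\[
 \sum_F(f(F)-\bar f)^2\le dW\sum_{F\sim F'}(f(F)-f(F'))^2,
\]
where the last sum is over unordered pairs.
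\end{theorem}

\begin{example}
For the rational normal curve of degree $n$ and the weights $0,1,4,\ldots,n^2$,
the dual graph is a path on $n$ vertices. The theorem gives the constant $n^2$,
and the best constant is asymptotic to $n^2/\pi^2$.
\end{example}

Let $\PD(w)$ be the set of reduced pipe dreams of $w\in S_n$, regarded as sets of
crosses in the $n\times n$ grid. The \emph{flip chain} stays at $D$ with
probability $1/2$. Otherwise it picks a box $p$ uniformly, and moves to the other
element of $\PD(w)$ contained in $D\cup\{p\}$ if there is one.

\begin{theorem}\label{thm:flip}
For every $w\in S_n$, the flip chain has spectral gap at least $1/(2n^6)$.
There is an FPRAS for $\Sch_w(1,\ldots,1)=|\PD(w)|$.
\end{theorem}

The Alexandrov--Fenchel inequality has been read as a spectral bound for graphs
of polytopes in \cite{Izm,NSS,SvH}. The description of vertical divisors by
potentials on a dual graph is classical for curves \cite{Zha}. In \cite{ALOV},
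log-concavity gives rapid mixing on the monomials of a polynomial. The states of
our chains are the objects counted by its coefficients.

\subsection{Transport and scales}

The algorithm starts at a coefficient equal to one and approaches the target by
steps $\alpha\mapsto\alpha-e_i+e_j$. At each step a random walk on a degenerate
curve converts a sample for one coefficient into a sample for the next. The walk
also measures the ratio of the two coefficients.

These ratios can be exponentially large. If $\lambda$ is strictly decreasing
with $m$ parts, then $K_{\lambda,\lambda}=1$ and
$K_{\lambda,\lambda-e_1+e_m}=2^{m-2}$. We therefore give each divisor a
\emph{scale}, learned by sampling, and degenerate its linear system at a rate
proportional to that scale.

The use of states with one defect, weighted by gradually learned estimates, is
due to Jerrum, Sinclair, and Vigoda \cite{JSV}. Pivoting between mixed cells is
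used for exact enumeration in \cite{Jen,Mal}. We also recall, without having the
texts at hand, that preprints of OpenAI from 2026 give schemes for common bases
of two matroids and for contingency tables. As we remember them, they derive a
transport inequality between defect classes from a Lorentzian signature and use
it in place of a spectral gap. We claim no priority for that idea, or for the
case of contingency tables in Theorem~\ref{thm:kostka}. No proof below depends on
those preprints.

\subsection{Organization}

Part~1 proves the inequalities. Section~\ref{sec:prelim} defines scales and
networks, and Section~\ref{sec:degen} proves Theorem~\ref{thm:poincare}.
Sections~\ref{sec:pipe} and~\ref{sec:cells} construct networks from pipe dreams
and mixed cells, and Theorem~\ref{thm:flip} is proved in the first of them.
Part~2 analyses the walk and the counting algorithm, and ends with the proofs of
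Theorems~\ref{thm:kostka} and~\ref{thm:mixed}. Exponents are not optimized.

\part{Inequalities from the Hodge index theorem}

\section{Lorentzian arrays, scales, and networks}\label{sec:prelim}

\subsection{Hyperbolic forms}

Call a real symmetric bilinear form \emph{hyperbolic} if it is positive definite
on no plane. We use two examples; see \cite[Theorems~4.1 and~4.6]{BH}. If
$\Theta$ is a product of $\dim Y-2$ nef classes on a smooth irreducible
projective variety $Y$, then $(\xi,\xi')\mapsto\xi\xi'\Theta$ is hyperbolic on
divisor classes. If $K_1,\ldots,K_{n-1}$ are polytopes in $\RR^{n+1}$, then
$\MV(\cdot,\cdot,K_1,\ldots,K_{n-1})$ is hyperbolic on differences of support
functions of polytopes.

Both transport inequalities will come from the following observation.

\begin{lemma}\label{lem:hyp}
Let $\langle\cdot,\cdot\rangle$ be hyperbolic. Suppose that
$\langle h,h\rangle=\langle D,h\rangle=0$, that $a=\langle A,h\rangle$ and
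$b=\langle B,h\rangle$ are positive, and that
$\langle A,A\rangle,\langle B,B\rangle\ge0$. Then
\[
 \Bigl(\frac{\langle D,A\rangle}a-\frac{\langle D,B\rangle}b\Bigr)^2
 \le\frac{2\langle A,B\rangle}{ab}\,\bigl(-\langle D,D\rangle\bigr).
\]
\end{lemma}

\begin{proof}
Suppose that some $\xi\perp h$ has positive square. The form is then negative
semidefinite on $\xi^\perp$, so the isotropic vector $h$ is orthogonal to both
$\xi^\perp$ and $\xi$. This contradicts $a>0$. Hence the form is negative
semidefinite on $h^\perp$. Apply Cauchy--Schwarz there to $D$ and $A/a-B/b$.
\end{proof}

\subsection{Ratios and scales}

A \emph{Lorentzian array} is a function
$N:\{\alpha\in\ZZ^m:|\alpha|=d\}\to\ZZ_{\ge0}$, zero outside $\ZZ_{\ge0}^m$, such
that $\sum N(\alpha)x^\alpha/\alpha!$ is Lorentzian. The multidegrees of an
irreducible variety and the mixed volumes of lattice polytopes are examples. The
support of $N$ is $M$-convex, and each matrix $(N(\beta+e_a+e_b))_{a,b}$ is
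hyperbolic \cite[Theorem~2.25]{BH}. By translation \cite[Lemma~7]{HMMS}, this
includes $\beta$ with negative entries. For $N(\alpha)>0$, put
\[
 \rho_{ij}=\rho_{ij}(\alpha)=\frac{N(\alpha-e_i+e_j)}{N(\alpha)}.
\]

\begin{lemma}\label{lem:ratios}
For all indices $i,j,k,l$,
\begin{gather}
 \rho_{ij}\rho_{jk}\le2\rho_{ik},\label{eq:triangle}\\
 N(\alpha-e_i-e_k+e_j+e_l)\le2(\rho_{ij}\rho_{kl}+\rho_{il}\rho_{kj})N(\alpha).
 \label{eq:exchange}
\end{gather}
\end{lemma}

\begin{proof}
Let $q$ be a hyperbolic matrix with nonnegative entries. For nonnegative vectors
$u,c,c'$ we have
\[
 q(u,u)q(c,c')\le2q(u,c)q(u,c').
\]
To see this, assume $q(u,u)=1$ and write $c=\lambda u+c_0$ and
$c'=\lambda'u+c_0'$ with $c_0,c_0'\perp u$. Then $-q(c_0,c_0)\le\lambda^2$ and
$-q(c_0',c_0')\le\lambda'^2$. Cauchy--Schwarz on $u^\perp$ gives
$q(c_0,c_0')\le\lambda\lambda'$, as required.

The choice $\beta=\alpha-e_i-e_j$ and $(u,c,c')=(e_j,e_i,e_k)$ gives
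\eqref{eq:triangle}. The choice $\beta=\alpha-e_i-e_k$ and
$(u,c,c')=(e_j+se_l,e_i,e_k)$ gives
\[
 q_{jl}q_{ik}\le\inf_{s>0}\frac{(q_{ji}+sq_{li})(q_{jk}+sq_{lk})}s
 =\bigl(\sqrt{q_{ji}q_{lk}}+\sqrt{q_{jk}q_{li}}\bigr)^2,
\]
which implies \eqref{eq:exchange}.
\end{proof}

\begin{definition}
A vector $r\in\RR_{>0}^m$ is a \emph{$P$-scale} for $\alpha$ if
$r_k\rho_{kl}\le Pr_l$ for all $k,l$.
\end{definition}

The $P$-scales form a convex cone. By \eqref{eq:triangle}, each row
$\rho_{i\bullet}$ satisfies the defining inequalities with $P=2$. A vector within
a factor $C$ of a $P$-scale in every coordinate is a $C^2P$-scale.

\subsection{Networks}

The next definition records what the random walk will need. Fix $\alpha$ and $i$
with $N(\alpha)>0$ and $\alpha_i>0$. Put
\[
 \gamma=\alpha-e_i,\qquad N_j=N(\gamma+e_j)=\rho_{ij}N_i .
\]

\begin{definition}
A \emph{network of cost $K$} for $(\alpha,i,r)$ is a finite graph on
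$V=V_1\sqcup\cdots\sqcup V_m$, with positive vertex masses $\nu(F)$ and edge
conductances $c_R$, such that $\nu(V_j)=N_j$ and
\begin{gather}
 \sum_j\frac{N_j}{r_j}+\sum_Rc_R\le K\,\frac{N_i}{r_i},\label{eq:size}\\
 \frac{N_j}{r_j}(\EE_jf-\EE_if)^2\le K\sum_Rc_R(\nabla_Rf)^2\label{eq:transport}
\end{gather}
for all $f:V\to\RR$ and all $j$ with $N_j>0$. Here $\EE_j$ is the $\nu$-weighted
mean over $V_j$, and $\nabla_Rf$ is the difference of $f$ along the edge $R$.
\end{definition}

If $r$ is a $P$-scale, then
\begin{equation}\label{eq:scale-use}
 \sum_j\frac{N_j}{r_j}\le mP\,\frac{N_i}{r_i},\qquad
 r_aN(\alpha+e_j-e_a)\le Pr_jN_i\quad\text{for all }a,j .
\end{equation}

\section{Degenerations over the projective plane}\label{sec:degen}

\subsection{Types and thickness}

Let $E=E_1\sqcup\cdots\sqcup E_m$ be a finite set, and let
$I\subset\CC[z_p:p\in E]$ be a prime ideal, homogeneous in each block. Choose
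integers $0\le\omega_p\le W_a$ for $p\in E_a$. Initial forms consist of the terms
of largest weight. Assume that $\operatorname{in}_\omega I$ is the
Stanley--Reisner ideal of a complex in which every facet meets every block and
every ridge lies in at most two facets. A ridge in two facets is called
\emph{interior}.

The polynomials $\tilde g=t^{\deg_\omega g}g(t^{-\omega}z)$, $g\in I$, generate an
ideal $\tilde I$. The ring $\CC[z,t]/\tilde I$ is a domain, and its fibre at
$t=0$ is defined by $\operatorname{in}_\omega I$ \cite[Theorem~15.17]{Eis}. In
particular the complex is pure. The \emph{type} of a face $G$ is
$(|G\cap E_a|-1)_a$. The number $N(\alpha)$ of facets of type $\alpha$ is a
multidegree of the irreducible variety $X\subset\prod_a\PP^{|E_a|-1}$ defined by
$I$. Thus $N$ is a Lorentzian array of degree $d=\dim X$.

Let $R$ be an interior ridge, with facets $R\cup\{p\}$ and $R\cup\{p'\}$. At the
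generic point of its coordinate subspace, the special fibre is the node
$z_pz_{p'}=0$. The completed local ring of the total space is a flat deformation
of this node. It therefore has the form
\[
 \mathbb K[[x,y,t]]/(xy-t^{k_R}),\qquad 1\le k_R\le\infty,
\]
where $\mathbb K$ is the residue field. We call $k_R$ the \emph{thickness} of $R$.
Suppose that two elements reduce modulo $t$ to unit multiples of $z_p$ and
$z_{p'}$, and that their product is divisible by $t^\tau$. Then, by flatness, the
deformation is trivial modulo $t^\tau$, and so $k_R\ge\tau$.

\subsection{The two inequalities}

In the following statement, sums over $R$ range over interior ridges, and
$\EE_jf$ is the mean of $f$ over the facets of type $\gamma+e_j$.

\begin{theorem}\label{thm:degen}
Let $f$ be a real function on the facets, and let $N(\alpha)>0$. If $\bar f$ is the
mean of $f$ over the facets of type $\alpha$, then
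\begin{equation}\label{eq:poincare}
 \sum_{F\text{ of type }\alpha}(f(F)-\bar f)^2
 \le\sum_a\alpha_aW_a\sum_{R\text{ of type }\alpha-e_a}\frac{(\nabla_Rf)^2}{k_R}.
\end{equation}
If $\alpha_i>0$, $N_j>0$, and $\beta=\alpha+e_j$, then
\begin{equation}\label{eq:degen-transport}
 (\EE_jf-\EE_if)^2\le\frac{2\sum_a\beta_aW_aN(\beta-e_a)}{N_iN_j}
 \sum_{R\text{ of type }\gamma}\frac{(\nabla_Rf)^2}{k_R}.
\end{equation}
\end{theorem}

\begin{proof}
\emph{The total space.} Adjoin variables $u_0,u_1$, and grade by $\ZZ^m\times\ZZ$
with
\[
 \deg z_p=(e_a,\omega_p)\quad(p\in E_a),\qquad \deg t=\deg u_0=\deg u_1=(0,1).
\]
These are the homogeneous coordinates of a fibre product of $m$ projective
bundles over $\PP^2$. The ideal $\tilde I$ is homogeneous, and defines in it an
irreducible variety $Y$ of dimension $d+2$. Let $h$ and $L_a$ be the classes of
degrees $(0,1)$ and $(e_a,W_a)$. They are nef: $L_a$ is generated by the products
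of $z_p$, $p\in E_a$, with forms of degree $W_a-\omega_p$ in $t,u_0,u_1$.

For a face $G$ meeting every block, let $Y_G$ be defined by $t=0$ and $z_p=0$ for
$p\notin G$. The divisor $Y_0=\{t=0\}$ has class $h$ and is the reduced union of
the $Y_F$ over all facets. On $Y_G$ we have
\[
 h^2=0,\qquad \prod_{p\in G\cap E_a}\bigl(L_a-(W_a-\omega_p)h\bigr)=0 .
\]
Let $G$ have type $\tau$. Restriction to a fibre shows that $hL^\sigma\cdot Y_G$ is
one for $\sigma=\tau$ and zero for the other $\sigma$ with $|\sigma|=|\tau|$. For
$|\sigma|=|\tau|+1$, the two relations then give
\begin{equation}\label{eq:height}
 L^\sigma\cdot Y_G=
 \begin{cases}
 \sum_{p\in G\cap E_a}(W_a-\omega_p),&\sigma=\tau+e_a,\\
 0,&\sigma\not\ge\tau .
 \end{cases}
\end{equation}
In the first case the value is at most $\sigma_aW_a$.

\emph{The divisor of a function.} The variety $Y$ is smooth wherever the Cartier
divisor $Y_0$ is smooth. The $d$-dimensional components of the singular locus of
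$Y_0$ are the $Y_R$, and there $Y$ has transversal type $xy=t^{k_R}$. Choose a
projective resolution $\tilde Y\to Y$ that is an isomorphism over the smooth
locus and is the minimal resolution over the generic point of each $Y_R$. Over
that point, the two branches of $Y_0$ are joined by a chain of $k_R-1$ components
of multiplicity one. The $k_R$ consecutive intersections map birationally to
$Y_R$. If $k_R=\infty$, the branches are separated and contribute nothing below.

Write the pullback of $Y_0$ as $\sum_Zm_ZZ$, and put $D=\sum_Zm_Zf_ZZ$. Here
$f_Z=f(F)$ on the strict transform of $Y_F$, the values are interpolated linearly
along each chain, and $f_Z=0$ on all other components. Since $\sum m_ZZ=h$,
\[
 D^2=\sum_Zm_Zf_Z^2\,Z\cdot h-\sum_{\{Z,Z'\}}m_Zm_{Z'}(f_Z-f_{Z'})^2\,Z\cdot Z' .
\]
Let $\Theta$ and $\Theta'$ be monomials in $h,L_1,\ldots,L_m$ of degrees $d$ and
$d+1$. Such a monomial vanishes on every cycle whose image in $Y$ has dimension
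below its degree. Therefore
\begin{align}
 D\Theta'&=\sum_Ff(F)\,\Theta'\cdot Y_F,\label{eq:linear}\\
 D^2\Theta&=\sum_Ff(F)^2\,h\Theta\cdot Y_F
            -\sum_R\frac{(\nabla_Rf)^2}{k_R}\,\Theta\cdot Y_R.\label{eq:square}
\end{align}

\emph{The Hodge index theorem.} For \eqref{eq:poincare}, assume $\bar f=0$ and take
$\Theta=L^\alpha$. Then $h^2\Theta=N(\alpha)>0$ and $Dh\Theta=0$, so
$D^2\Theta\le0$. Substitute \eqref{eq:height} in \eqref{eq:square}.

For \eqref{eq:degen-transport}, use the form
$\langle\xi,\xi'\rangle=\xi\xi'hL^\gamma$. We have
$\langle h,h\rangle=\langle D,h\rangle=0$ and $\langle L_j,h\rangle=N_j$. By
\eqref{eq:linear} and \eqref{eq:square},
\[
 \langle D,L_j\rangle=N_j\,\EE_jf,\qquad
 -\langle D,D\rangle=\sum_{R\text{ of type }\gamma}\frac{(\nabla_Rf)^2}{k_R}.
\]
The formulas for $L_j$ also hold for $L_i$. Finally, \eqref{eq:height} gives
\[
 \langle L_i,L_j\rangle=\sum_FL^\beta\cdot Y_F\le\sum_a\beta_aW_aN(\beta-e_a).
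\]
Apply Lemma~\ref{lem:hyp} with $A=L_i$ and $B=L_j$.
\end{proof}

Theorem~\ref{thm:poincare} is the case $m=1$ of \eqref{eq:poincare}.

\section{Pipe dreams}\label{sec:pipe}

Let $I_w\subset\CC[z_{ab}:1\le a,b\le n]$ be the ideal of the matrix Schubert
variety of $w\in S_n$. It is prime and generated by minors \cite{Ful}. These
minors form a Gr\"obner basis for every term order that selects antidiagonals.
The initial ideal is the Stanley--Reisner ideal of the complex whose facets are
the complements of the elements of $\PD(w)$ \cite[Theorem~B]{KM05}. This complex
is a ball or a sphere \cite{KM04}, so each ridge lies in at most two facets.

Take the rows as blocks. Every facet contains the last column. A pipe dream has
\emph{content} $\mu$ if it has $\mu_a$ crosses in row $a$. Its facet then has type
$\alpha_a=n-1-\mu_a$, and $N(\alpha)=[x^\mu]\Sch_w$.

The rows may be degenerated at very different rates, provided that the rates
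decrease.

\begin{lemma}\label{lem:thick}
Let $r_1\ge\cdots\ge r_n$ be positive integers, and put $s_a=(n+1-a)r_a$ and
$\omega_{ab}=s_ab$. Then $\omega_{ab}\le n^2r_a$, and
$\operatorname{in}_\omega I_w$ is the antidiagonal initial ideal. If the facets of an
interior ridge $R$ add boxes $p,p'$ in rows $j,j'$, then
$k_R\ge\max(r_j,r_{j'})$.
\end{lemma}

\begin{proof}
Put $s_{n+1}=0$, so that $s_a-s_{a+1}\ge r_a$. A term of a minor has weight
$\sum_a(s_a-s_{a+1})\sigma_a$, where $\sigma_a$ is the sum of the columns that it
uses in rows $1,\ldots,a$. The antidiagonal is the only term that maximizes every
$\sigma_a$. Thus $\operatorname{in}_\omega I_w$ contains the antidiagonal ideal, and
equality follows by comparing Hilbert functions.

The nonface $R\cup\{p,p'\}$ contains the antidiagonal of some minor $g\in I_w$.
This antidiagonal contains both $p$ and $p'$, so we may assume $j<j'$. Expand $g$
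by Laplace's rule along its rows of index at most $j$. One product $\pm g_1g_2$
contains the antidiagonal. Every term outside this product has a smaller
$\sigma_j$, and so loses at least $r_j$ in weight. Hence
$\tilde g\equiv\pm\tilde g_1\tilde g_2\pmod{t^{r_j}}$. Modulo $t$, the two factors
are $z_p$ and $z_{p'}$ times signed monomials in the variables of $R$. Therefore
$k_R\ge r_j$.
\end{proof}

These thicknesses match the weights of a Metropolis chain.

\begin{proposition}\label{prop:pipe}
Let $r$ be a weakly decreasing rational $P$-scale for $\alpha$, and let
$\alpha_i>0$. Let $V_j$ be the set of facets of type $\gamma+e_j$, with unit masses.
Take the interior ridges of type $\gamma$ as edges, with
$c_R=1/\max(r_j,r_{j'})$ for an edge between $V_j$ and $V_{j'}$. This is a network
of cost $2n^4P$.
\end{proposition}

\begin{proof}
Both conditions are unchanged when $r$ is multiplied by a constant, so assume that
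$r$ is integral. Each vertex has at most $n$ edges, so
$\sum_Rc_R\le n\sum_jN_j/r_j$. With \eqref{eq:scale-use}, this gives
\eqref{eq:size}. In \eqref{eq:degen-transport} we have $\beta_a\le n$,
$W_a=n^2r_a$, and $1/k_R\le c_R$. By \eqref{eq:scale-use}, the sum over $a$ is at
most $n^4Pr_jN_i$. This gives \eqref{eq:transport}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flip}]
Take $r=(1,\ldots,1)$ in Lemma~\ref{lem:thick}, and apply
Theorem~\ref{thm:poincare} with $d\le n^2$ and $W=n^2$. Each flip has probability
$1/(2n^2)$ in both directions, so the gap is at least $1/(2n^6)$. There are at most
$2^{n^2}$ states, so the chain mixes in polynomial time.

For $w\ne w_0$, let $i$ be least with $i+w(i)\le n$. Adding the cross $(i,w(i))$ is
a bijection from $\PD(w)$ onto a disjoint union of at most $n$ sets $\PD(w')$, with
$w'\in S_n$ and $\ell(w')=\ell(w)+1$ \cite{Knu}. By sampling, find such a $w'$ with
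$|\PD(w')|/|\PD(w)|\ge1/(2n)$, and estimate this ratio to relative error
$\varepsilon/(2n^2)$. After at most $\binom n2$ steps we reach $w_0$, which has one
pipe dream.
\end{proof}

\section{Mixed cells}\label{sec:cells}

\subsection{Random liftings}

Let $n\ge2$, and let $Q_1,\ldots,Q_m\subset\ZZ^n$ be nonempty sets with at most $q$
points in total. Points of different sets are regarded as distinct. Let
$N(\alpha)$ be the mixed volume in which $\conv Q_a$ occurs $\alpha_a$ times.

Fix a positive rational vector $r$ and $\delta\in(0,1)$, and put
$M=\lceil2q2^q/\delta\rceil$. Choose independent $\xi_p$ uniformly from
$\{1/M,2/M,\ldots,1\}$, and set
\[
 \omega_p=r_a\xi_p\quad(p\in Q_a),\qquad
 g_a(y)=\max_{p\in Q_a}(p\cdot y+\omega_p).
\]

A \emph{cell} $F$ consists of nonempty sets $F_a\subseteq Q_a$ such that, for base
points $p_a\in F_a$, the vectors $p-p_a$ with $p\in F_a\setminus\{p_a\}$ together
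form a basis of $\RR^n$. Its \emph{type} is $(|F_a|-1)_a$, and its mass $\nu(F)$ is
the absolute determinant of this basis. There is a unique point $y_F$ at which
$p\cdot y+\omega_p$ is constant on each $F_a$. For $p\in Q_a\setminus F_a$, the
\emph{slack} $s_F(p)$ is that constant minus $p\cdot y_F+\omega_p$. Thus
$s_F(p)/r_a+\xi_p$ does not depend on $\xi_p$.

A cell is \emph{active} if all its slacks are positive. The lifting is
\emph{generic} if $|s_F(p)|\ge r_a/M$ for all $F$, $a$, and $p\in Q_a\setminus F_a$.
By a union bound, this fails with probability at most $2q2^q/M\le\delta$. For a
generic lifting, the active cells are the full-dimensional cells of a fine mixed
subdivision. Those of type $\alpha$ have total mass $N(\alpha)$ \cite[\S2]{HS}.

Let $\alpha\in\{0,1\}^m$ with $N(\alpha)>0$ and $\alpha_i=1$. Let $\Gamma$ be the set
of $y$ at which the maximum $g_a(y)$ is attained at least twice for every $a$ with
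$\gamma_a=1$. For a generic lifting, $\Gamma$ is a graph with straight edges. Its
vertices are the points $y_F$, where $F$ lies in one of the sets
\[
 V_j=\{\text{active cells of type }\gamma+e_j\}.
\]
The edges at $F\in V_j$ correspond to deleting one point of $F_j$, so there are at
most three. The other end of an edge, if it exists, is found by a ratio test.

Along an edge $R$, the maximizers form $n-1$ segments orthogonal to $R$. Let $m_R$
be the $(n-1)$-dimensional volume of their sum. For a bounded edge of Euclidean
length $\ell_R$, put $c_R=m_R/\ell_R$. Suppose that $R$ joins $F$ to $F'$, and that
$p'$ is the point of $F'$ outside $F$. Along $R$, the slack of $p'$ falls from
$s_F(p')$ to zero at the rate $\nu(F')/m_R$. Hence
\begin{equation}\label{eq:conductance}
 c_R=\nu(F')/s_F(p').
\end{equation}
All local data of the graph are therefore computable in polynomial time.

\subsection{The cost of the network}

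The Alexandrov--Fenchel inequality controls transport, and the randomness of the
lifting controls short edges. The second argument is of the kind used in smoothed
analysis \cite{BV}.

\begin{proposition}\label{prop:cells}
Let $r$ be a $P$-scale for $\alpha$. With probability at least $1-2\delta$, the
lifting is generic and the vertices and bounded edges of $\Gamma$ form a network of
cost $4mqP(1+\ln M)/\delta$.
\end{proposition}

\begin{proof}
\emph{Transport.} Fix a generic lifting. Let $\hat Q_a\subset\RR^{n+1}$ be the convex
hull of the points $(p,0)$ and $(p,\omega_p)$ for $p\in Q_a$, and let $h$ be the
vertical unit segment. Identify polytopes with their support functions, and put
\[
 \langle\phi,\psi\rangle=\MV\bigl(\phi,\psi,(\hat Q_a)_{\gamma_a=1}\bigr).
\]
This form is defined on all continuous, positively homogeneous, piecewise linear
functions, since these are differences of support functions.

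Suppose that $\phi$ is supported on the cone over a compact subset of
$\RR^n\times\{1\}$. The mixed volume of polytopes is the sum, over unit vectors $u$,
of the first support function at $u$ times the mixed volume of the $u$-faces of the
others \cite[\S5.1]{Sch}. For a polytope $\psi$, this gives
\[
 \langle\phi,\psi\rangle=\sum_y\phi(y,1)\,
 \MV\bigl(\psi^y,(\hat Q_a^y)_{\gamma_a=1}\bigr),
\]
where a superscript $y$ denotes the face in direction $(y,1)$, projected to $\RR^n$.
In particular,
\begin{equation}\label{eq:toric-linear}
 \langle\phi,h\rangle=0,\qquad
 \langle\phi,\hat Q_j\rangle=\sum_{F\in V_j}\nu(F)\,\phi(y_F,1).
\end{equation}
A second application of the same formula, now in $\RR^n$, gives
\begin{equation}\label{eq:laplace}
 \langle\phi,\psi\rangle=\sum_{y\in\Gamma}\phi(y,1)\sum_um_{R(u)}\,\partial_u\psi(y,1).
\end{equation}
Here $u$ runs over the unit directions leaving $y$ along $\Gamma$, and $R(u)$ is the
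edge in direction $u$. By linearity, \eqref{eq:laplace} holds for every piecewise
linear $\psi$.

Given $f:V\to\RR$, extend it linearly over the bounded edges. On each ray let it fall
linearly to zero over a length $T$, and set it to zero on the rest of $\Gamma$. Using
a triangulation, extend it to a compactly supported piecewise linear function on
$\RR^n\times\{1\}$. Let $\phi$ be the homogeneous extension, which is zero on the
lower half-space. Summation by parts in \eqref{eq:laplace} gives
\[
 -\langle\phi,\phi\rangle=\sum_Rc_R(\nabla_Rf)^2+O(1/T).
\]
We also have $\langle h,h\rangle=0$ and $\langle\hat Q_j,h\rangle=N_j$. Put
$\beta=\alpha+e_j$. Since $\hat Q_a\subseteq\conv Q_a+r_ah$, monotonicity and
\eqref{eq:scale-use} give
\[
 \langle\hat Q_i,\hat Q_j\rangle\le\sum_a\beta_ar_aN(\beta-e_a)\le(n+1)Pr_jN_i .
\]
Apply Lemma~\ref{lem:hyp} with \eqref{eq:toric-linear}, and let $T\to\infty$. This
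proves \eqref{eq:transport} with the constant $2(n+1)P$.

\emph{Total conductance.} Name the ends $F\in V_j$ and $F'\in V_{j'}$ of each bounded
edge so that $\nu(F')/r_{j'}\le\nu(F)/r_j$. By \eqref{eq:conductance},
\[
 \sum_Rc_R\le3\sum_a\sum_{p\in Q_a}\sum_j\frac1{r_j}
 \sum_{F\in V_j,\ p\notin F_a}\nu(F)\,\frac{r_a}{s_F(p)} .
\]
Fix $p$, and condition on all variables except $\xi_p$. If the lifting is generic,
it remains generic after $p$ is deleted, and every cell in the inner sum remains
active. The active cells of type $\gamma+e_j$ after this deletion do not depend on
$\xi_p$. Their total mass is at most $N_j$, by monotonicity of mixed volumes.

For each such cell, $s_F(p)/r_a$ is uniform on a progression of $M$ terms with
difference $1/M$. Its $k$th smallest value that is at least $1/M$ is at least $k/M$.
These values contribute at most $\sum_{k\le M}1/k$ to the expectation of
$r_a/s_F(p)$. Therefore
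\[
 \EE\Bigl[\mathbf1_{\text{generic}}\sum_Rc_R\Bigr]
 \le3q(1+\ln M)\sum_j\frac{N_j}{r_j}.
\]
Markov's inequality and \eqref{eq:scale-use} give \eqref{eq:size}.
\end{proof}

\part{Approximation schemes}

\section{Transport along a network}\label{sec:walk}

A network need not be connected, so its walk need not mix from a fixed vertex.
Inequality \eqref{eq:transport} gives convergence when the walk starts from a random
vertex of $V_i$. Below, a \emph{sample of $V_j$} is a vertex of $V_j$ drawn with
probability proportional to $\nu$.

\begin{proposition}\label{prop:walk}
Consider a network of cost $K$, and suppose that one sample of $V_i$ is given. Up to
total variation error $\delta$, a walk of length polynomial in $m$, $K$, and
$1/\delta$ produces either of the following:
\begin{enumerate}
\item an index $j$, drawn with probability proportional to $\rho_{ij}/r_j$;
\item a sample of $V_j$, for any prescribed $j$ with $r_i\rho_{ij}\ge r_j/K$.
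\end{enumerate}
\end{proposition}

\begin{proof}
Put $b(F)=\nu(F)/r_j$ for $F\in V_j$. Let $\pi$ be the probability measure
proportional to $b$, and write $\pi_j=\pi(V_j)$. Then $\pi_i\ge1/K$ by
\eqref{eq:size}. On $L^2(\pi)$ consider the positive semidefinite operator
\[
 \mathcal Lf(F)=\frac1{b(F)}\sum_{R=FF'}c_R\bigl(f(F)-f(F')\bigr).
\]
A \emph{round} is the following walk. At $F$, stop or cross an incident edge $R$,
with probabilities proportional to $b(F)$ and $c_R$, and continue until the first
stop. Conditioning on the first step shows that a round has transition operator
$S=(1+\mathcal L)^{-1}$.

Let $g$ have mean zero and be constant on each $V_j$. By Cauchy--Schwarz and
\eqref{eq:transport},
\[
 \langle g,f\rangle^2\le\|g\|^2\sum_j\pi_j(\EE_jf-\EE_if)^2
 \le mK\|g\|^2\langle f,\mathcal Lf\rangle .
\]
Take $f=S^{2T}g$. Since $\lambda(1+\lambda)^{-2T}\le1/(2T)$ for $\lambda\ge0$, we
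have $\langle f,\mathcal Lf\rangle\le\|S^Tg\|^2/(2T)$. Hence
\[
 \|S^Tg\|\le\eta\|g\|,\qquad\eta=\sqrt{mK/(2T)}.
\]
For a union $U$ of classes, the choice $g=\mathbf1_U-\pi(U)$ gives
\begin{equation}\label{eq:relax}
 \bigl\|(\pi|_U)S^T-\pi(U)\pi\bigr\|_1\le\eta ,
\end{equation}
where $\pi|_U$ is the unnormalized restriction. Thus, after $T$ rounds from a sample
of $V_i$, the law of the walk is within $K\eta$ of $\pi$. Reporting the class of the
current vertex proves (1).

For (2), we have $\pi_j\ge K^{-2}$. Inspect the walk after $T,2T,\ldots,JT$ rounds,
and return the first inspected vertex that lies in $V_j$. Put $U=V\setminus V_j$.
Let $\sigma_k$ be the law of the $k$th inspected vertex, restricted to the event that
all earlier ones lie in $U$. Then $\sigma_{k+1}=(\sigma_k|_U)S^T$, so
\eqref{eq:relax} gives by induction
\[
 \bigl\|\sigma_k-\pi(U)^{k-1}\pi\bigr\|_1\le(K+k)\eta .
\]
The output has law $\sum_k\sigma_k|_{V_j}$. This is within
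$J(K+J)\eta+(1-K^{-2})^J$ of the required law. Choose $J$, and then $T$, polynomially
large.

It remains to count steps. Let $c(F)$ be the total conductance at $F$. A round started
from $\pi$ ends at $F$ with probability $\pi(F)$, so it visits $F$ on average
$\pi(F)(1+c(F)/b(F))$ times. By \eqref{eq:size}, its expected length is at most
$1+2K$. Our initial law is at most $K\pi$, so the expected total length is at most
$KJT(1+2K)$. Abort the walk after $2/\delta$ times this number of steps.
\end{proof}

\section{Scales and the counting algorithm}\label{sec:count}

\subsection{Transport schemes}

Let $N$ be a Lorentzian array with $N\le2^L$ and $m,d\le L$. Fix a target $\alpha^*$
and a starting point $\alpha^0$ with $N(\alpha^0)=1$. Put $P=720$. Call $(\alpha,r)$
\emph{admissible} if $\alpha$ lies coordinatewise between $\alpha^0$ and $\alpha^*$,
$N(\alpha)>0$, and $r$ is a rational $P$-scale for $\alpha$.

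\begin{definition}
A \emph{transport scheme} specifies a $1$-scale $r^0$ for $\alpha^0$, of bit size
polynomial in $L$. For each $\delta>0$, it attaches a probability law
$\Law_{\alpha,r}$ to each admissible pair, and provides the following procedures for
admissible pairs.
\begin{itemize}
\item[(S)] Sample $\Law_{\alpha^0,r^0}$.
\item[(R)] From a sample of $\Law_{\alpha,r}$, sample $\Law_{\alpha,r'}$, where
$r/2\le r'\le2r$.
\item[(I)] From a sample of $\Law_{\alpha,r}$ and an index $i$ with $\alpha_i>0$, draw
$j$ with probability proportional to $\rho_{ij}/r_j$.
\item[(M)] From a sample of $\Law_{\alpha,r}$, sample $\Law_{\alpha-e_i+e_j,r}$, where
$i\ne j$ and $r_i\rho_{ij}\ge r_j/P$.
\end{itemize}
Each procedure has total variation error at most $\delta$, and runs in time
polynomial in $L$, $1/\delta$, and the bit size of the scales.
\end{definition}

\subsection{Learning the scales}

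A scheme supplies only the first scale. All later scales can be found by sampling.

\begin{theorem}\label{thm:count}
A transport scheme gives an FPRAS for $N(\alpha^*)$, with running time polynomial in
$L$ and $1/\varepsilon$.
\end{theorem}

\begin{proof}
Any two $P$-scales $r,r'$ for $\alpha$ are joined by polynomially many calls to (R).
Indeed, for $s$ comparable to their bit size, use the sequence
\[
 r,\ r+2^{-s}r',\ r+2^{1-s}r',\ \ldots,\ r+r',\ 2^{-1}r+r',\ \ldots,\ 2^{-s}r+r',\ r' .
\]
The algorithm maintains a point $\alpha$, a $180$-scale $r$ for it, and a list of
calls, beginning with (S), that samples $\Law_{\alpha,r}$. Whenever a sample is
needed, the whole list is run again with fresh randomness. We can therefore call (I)
independently, as often as needed, at any known $P$-scale for $\alpha$. We first
describe one step from $\alpha\ne\alpha^*$, assuming that the procedures are exact
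and that all estimates succeed.

\emph{Rough ratios.} If $\alpha_i=0$, then $\rho_{i\bullet}=e_i$. Otherwise put
\[
 u^0=180\,r/r_i\ge\rho_{i\bullet},\qquad z^s=\rho_{i\bullet}+2^{-s}u^0 .
\]
Each $z^s$ is a $180$-scale. We compute vectors $u^s$ within a factor $2$ of $z^s$,
beginning with $u^0$. Such a vector is a $P$-scale. The probabilities $\pi_j$ in (I)
at $u^s$ satisfy
\[
 \frac{\rho_{ij}}{u^s_j}=\frac{\pi_j}{\pi_iu_i^s}\le2,\qquad
 \frac12\le u_i^s\le362,\qquad \pi_i\ge\frac1{724m}.
\]
Hence polynomially many samples determine every $\rho_{ij}$ up to an additive error
$u_j^s/20$, which is at most $z_j^{s+1}/5$. Add $2^{-s-1}u^0$ to these estimates, and
round each entry to a power of two within a factor $\sqrt2$. The result is a valid
$u^{s+1}$.

Stop when every entry of $2^{-s}u^0$ is below $2^{-L}/10$. A nonzero ratio is at least
$2^{-L}$. Thus $\rho_{ij}=0$ exactly when $u_j^s<2^{-L}/2$, and otherwise $u_j^s$ is
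within a factor $3$ of $\rho_{ij}$. We now know the whole matrix $\rho$ within a
factor $3$.

\emph{The next point.} Choose $i,j$ with $\alpha_i>\alpha_i^*$, $\alpha_j<\alpha_j^*$,
and $\rho_{ij}>0$. If there is no such pair, then $N(\alpha^*)=0$ by $M$-convexity, and
we return zero. Otherwise put $\alpha'=\alpha-e_i+e_j$ and
\[
 z=\rho_{i\bullet}+\frac{2^{-2L}}m\sum_k\rho_{k\bullet}.
\]
This is a $2$-scale for $\alpha$, with $z_i\ge1$ and $z_j\le2\rho_{ij}$. By
\eqref{eq:exchange},
\[
 \rho_{kl}(\alpha')\le2\Bigl(\rho_{kl}+\frac{\rho_{il}\rho_{kj}}{\rho_{ij}}\Bigr)
 \le2\Bigl(\frac{2z_l}{z_k}+\frac{2z_l}{z_i}\cdot\frac{2z_j}{z_k}\cdot\frac2{z_j}\Bigr)
 \le20\,\frac{z_l}{z_k}.
\]
Define $r'$ by the formula for $z$, with the rough estimates in place of $\rho$. It is
within a factor $3$ of $z$. Hence it is a $180$-scale for both $\alpha$ and $\alpha'$,
and $r_i'\rho_{ij}\ge r_j'/18$. Its entries have $O(L)$ bits.

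In (I) at $r'$, both $\pi_i$ and $\pi_j$ are at least a constant divided by $m$. We can
therefore estimate
\[
 \frac{N(\alpha')}{N(\alpha)}=\rho_{ij}=\frac{\pi_jr_j'}{\pi_ir_i'}
\]
to relative error $\varepsilon/(2L)$. Append to the list the calls that rescale $r$ to
$r'$, followed by one call to (M). Continue from $(\alpha',r')$.

After at most $d$ steps we reach $\alpha^*$, and we return the product of the
estimated ratios. There are polynomially many estimates. By Hoeffding's inequality,
polynomially many samples make all of them succeed with probability at least $7/8$. The
total number $C$ of calls is polynomial and does not depend on $\delta$. Take
$\delta=1/(8C)$. Total variation errors add under composition, so the inexact procedures
lower the success probability by at most $1/8$. A run that exceeds the time bound of a
successful run is aborted.
\end{proof}

\section{The two schemes}\label{sec:final}

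\subsection{Stanley symmetric functions and Kostka numbers}

Symmetry allows the rows to be arranged in the order that
Proposition~\ref{prop:pipe} requires.

\begin{proof}[Proof of Theorem~\ref{thm:kostka}]
Pad $\mu$ with zeros to a length $m\ge k$. Put $n=m+k$ and $w=1^m\times v$, and take
$L=n^2$. We may assume that $|\mu|=\ell(v)$ and that every $\mu_a<k$, since otherwise
the coefficient is zero. Reading rows identifies the pipe dreams of $w$ supported in the
first $m$ rows with the reduced factorizations of $v$ into $m$ decreasing words
\cite{BJS,BB}. Put $N(\alpha)=[x^{\mu'}]F_v$, where $\mu'_a=n-1-\alpha_a$ for $a\le m$.
This array is symmetric. It is Lorentzian, because it is obtained from the array of
Section~\ref{sec:pipe} by differentiation and restriction.

Given $(\alpha,r)$, relabel the $m$ indices so that $r$ is weakly decreasing, breaking
ties in a fixed way. Let $\Law_{\alpha,r}$ be the uniform law on the pipe dreams with the
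relabelled content.

For (S), use the top pipe dream, which lies in the first $m$ rows. Every other pipe dream
is obtained from it by chute moves, each of which lowers one cross \cite{BB}. Its type
$\alpha^0$ therefore has $N(\alpha^0)=1$ and $\rho_{ij}=0$ for $i<j$. Thus
$r_a^0=2^{-La}$ is a $1$-scale.

For (R), we need a computable bijection that exchanges the lengths of two adjacent factors.
The crystal operators of Morse and Schilling \cite{MS} are given by an explicit pairing
rule on two adjacent decreasing factors. They preserve the product and transfer one unit of
length. Reflection in a crystal string is the required bijection, and at most $m^2$ such
exchanges give any relabelling.

For (I) and (M), extend the sorted scale by $r_a=2^{-L}r_m$ for $m<a\le n$. The extra rows
contain no crosses, so $\rho_{aj}=0$ when $j>m$ and $a\ne j$. For $a>m$ and $j\le m$ we have
$r_a\rho_{aj}\le r_m\le r_j$. The extension is therefore a weakly decreasing $P$-scale for
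the full array. Apply Propositions~\ref{prop:pipe} and~\ref{prop:walk}. Flips are
computable in polynomial time, so Theorem~\ref{thm:count} gives the FPRAS.

Every skew Schur function $s_{\lambda/\kappa}$ equals $F_v$ for an explicit $321$-avoiding
permutation $v$ on $O(|\lambda|)$ letters \cite[\S2]{BJS}. The number of reduced words of
$v$ is $[x_1\cdots x_{\ell(v)}]F_v$. This proves the remaining assertions.
\end{proof}

\begin{remark}
Proposition~\ref{prop:pipe} holds for every Schubert polynomial. Without symmetry, however,
the scales found by the algorithm need not decrease along the rows. This is why the proof
does not cover all Schubert coefficients.
\end{remark}

\subsection{Mixed volumes}

For polytopes the scales may occur in any order, but a change of scale changes the
subdivision. We treat this change as one more transport.

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
Assume $n\ge2$. Put $m=2n$ and $Q_{n+a}=\{0,e_a\}$, and take
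$\alpha^0=(0^n,1^n)$ and $\alpha^*=(1^n,0^n)$. Then $N(\alpha^0)=1$, and every admissible
$\alpha$ lies in $\{0,1\}^m$. Choose $L$ at least the input size and polynomial in it, with
$m\le L$ and $N\le2^L$. Let $q$ be twice the total number of points. Apply
Section~\ref{sec:cells} with $\delta/(10m)$ in place of $\delta$.

A sample of $\Law_{\alpha,r}$ consists of the random variables $\xi_p$ and an active cell $F$
of type $\alpha$, chosen with probability $\nu(F)/N(\alpha)$. A nongeneric lifting is recorded
as a failure. When $\alpha_a=0$, the singleton $F_a$ is the maximizer of $g_a$ at $y_F$, and
$y_F$ is determined by the other sets. Such a set $Q_a$ can therefore be added, deleted, or
rescaled by recomputing one maximum.

The vector $r^0$ with entries $2^L$ for $a\le n$ and $1$ for $a>n$ is a $1$-scale for
$\alpha^0$. There is one active cell of type $\alpha^0$, and the coordinate segments determine
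it. This gives (S). Procedures (I) and (M) follow from Propositions~\ref{prop:cells}
and~\ref{prop:walk}, applied conditionally on the lifting.

For (R), change one coordinate of $r$ at a time. The intermediate vectors are $4P$-scales,
and only indices $i$ with $\alpha_i=1$ need attention. Adjoin a copy $Q_{m+1}$ of $Q_i$, with
scale $r_i'$ and fresh random variables. The enlarged vector is an $8P$-scale for
$(\alpha,0)$, and $\rho_{i,m+1}=1$. By Propositions~\ref{prop:cells} and~\ref{prop:walk}, we
can pass to a sample of type $\alpha-e_i+e_{m+1}$. Now delete $Q_i$ and give its index to the
copy. The result has the required law for the new scale.

This completes the transport scheme, and Theorem~\ref{thm:count} applies.
\end{proof}

\end{document}
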